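\documentclass[english,floatfix]{revtex4}

\usepackage{amsmath,amssymb}
\usepackage{babel}
\newcommand{\Lb}{\underline{L}}

\begin{document}
\title{Nonlinear stability of rotating BTZ black strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the four-dimensional BTZ black string is asymptotically stable as a solution of the full vacuum Einstein equations with reflecting boundary conditions. The result holds for every mass and every non-extremal rotation, and no symmetry is imposed on the perturbation. Small smooth perturbations exist for all future time and decay exponentially at the rate $r_+-r_-$, where $r_\pm$ are the horizon radii in $AdS$ units. This rate is optimal, and the leading late-time behavior is a pair of waves running around the string in opposite directions. Massless fermions decay at the same rate. When the extra dimension is cut off by branes we show, at the linear level, that no normalizable mode grows, whatever its Kaluza-Klein mass.
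\end{abstract}

\maketitle

\section{Introduction}

A horizon which extends along an extra dimension need not be stable. Gregory and Laflamme found that Schwarzschild black strings have growing modes of long wavelength \cite{GL}, and Gubser and Mitra conjectured that such modes accompany local thermodynamical instability \cite{GM}. A simple testing ground for these ideas is the BTZ black string \cite{EHM}, which is foliated by BTZ black holes \cite{BTZ}. With the $AdS$ radius set to one, its metric is
\begin{equation}\label{string}
ds^2=dz^2+\cosh^2\!z\left[-N^2dt^2+\frac{dr^2}{N^2}+r^2\Big(d\varphi-\frac{r_+r_-}{r^2}dt\Big)^2\right],\qquad
N^2=\frac{(r^2-r_+^2)(r^2-r_-^2)}{r^2},
\end{equation}
where $z\in\mathbb R$, $\varphi$ has period $2\pi$, and $0\le r_-<r_+$. It solves
\begin{equation}\label{einstein}
R_{AB}=-3g_{AB}.
\end{equation}

The stability of this solution has been disputed. Emparan, Horowitz and Myers compared its entropy with that of a black hole localized on a brane and argued that the string can become unstable \cite{EHM}. Kang, and Kang and Lee, found no growing gravitational mode \cite{Kang}. Liu and Wang studied fermionic, scalar and $s$-wave tensor perturbations of the static string \cite{LW}. They obtained decaying modes when the squared Kaluza-Klein mass $m_{\rm KK}^2$ is at least $1$, $2$ and $3$ respectively, and concluded that the string can be unstable below these thresholds. Moon and Myung kept only the faster fall-off at infinity and found the $s$-wave stable for every $m_{\rm KK}^2>0$ \cite{MM}. Related results are the exact quasinormal frequencies of the BTZ black hole \cite{BSS,DD} and the mode stability of massless topological black holes \cite{BM}.

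All of this work is linear, and in $AdS$ the absence of growing modes says little about the nonlinear evolution. There is strong evidence that $AdS$ itself is unstable under reflecting boundary conditions \cite{BR}. Waves on Schwarzschild-$AdS$ decay only logarithmically \cite{HS2}, and weak turbulence has been found there in a nonlinear model \cite{KM}. Nonlinear stability theorems for spherical and toroidal $AdS$ black holes were proved in \cite{HS1,DW} under symmetry assumptions. We know of no nonlinear result for the BTZ black string.

In this work we prove that the complete string (\ref{string}) is nonlinearly stable in the whole non-extremal range, without symmetry, and we find the exact rate at which it settles down. Section II treats the massless fermion, by an argument which applies to any nonzero spin and allows for sources. In Section III we write the Einstein equations as four such fermion equations coupled to ordinary differential equations, and prove the main estimate, Eq.~(\ref{main}). For local existence we rely on Friedrich \cite{F95,F14}, whose use of the rescaled Weyl tensor we also follow. Energy estimates for this tensor on $AdS$ were developed in \cite{HLSW,Nu}, and the metric was recovered from it by radial integration in \cite{HSh}. The damping gained by differentiation below is a form of the red-shift effect \cite{DR}.

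\section{Fermion Perturbation}

We first introduce coordinates which are regular both at the future horizon and at infinity. We then derive a decay estimate without separating variables.

\subsection{Perturbation Equation}

Put $\sigma=r_+-r_-$ and $\rho=r_++r_-$, so that $0<\sigma\le\rho$. Define $(\tau,\xi,X,Y)$ and $(U,V,x,y)$ by
\begin{gather}
R=\sqrt{\frac{r_+^2-r_-^2}{r^2-r_-^2}},\qquad X=R\tanh z,\qquad Y=\frac{R}{\cosh z},\\
U=\frac{e^{-\sigma(t+\varphi)}}{\sqrt{1-R^2}}=e^{-\sigma(\tau+\xi)},\qquad
V=\frac{e^{-\rho(t-\varphi)}}{\sqrt{1-R^2}}=e^{-\rho(\tau-\xi)},\qquad
\eta=\sqrt{UV},\quad x=\eta X,\quad y=\eta Y.
\end{gather}
The metric (\ref{string}) takes the Poincar\'e form
\begin{equation}\label{poincare}
ds^2=y^{-2}\left(-dU\,dV+dx^2+dy^2\right).
\end{equation}
The time $\tau$ differs from $t$ by a function of $r$, and $\xi$ has period $2\pi$. The exterior is the half disc $R^2=X^2+Y^2<1$, $Y>0$. The future horizon lies at $R=1$ and conformal infinity at $Y=0$. We work in the larger region
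\begin{equation}
\mathcal D:\qquad \tau\ge0,\qquad |X|\le2,\qquad 0\le Y\le2,
\end{equation}
whose slices of constant $\tau$ are spacelike and are denoted by $\Sigma_\tau$.

A massless Dirac field multiplied by $y^{-3/2}$ obeys the flat Dirac equation, and so consists of two Weyl spinors. We use the null frame $n=-2\partial_U$, $l=-2\partial_V$, $m=\partial_x+i\partial_y$. The Weyl equation is then the case $s=1/2$ of the equations for a massless field of spin $s$ \cite{NP},
\begin{equation}\label{flat}
n\psi_k-m\psi_{k+1}=0,\qquad l\psi_{k+1}-\bar m\psi_k=0,\qquad k=0,\dots,2s-1.
\end{equation}
The reflecting (bag) boundary condition makes the components of the two spinors complex conjugate at $y=0$, up to a constant phase which we absorb. Passing to their sum and to $i$ times their difference, we may consider a single spinor with real boundary values.

To make Eq.~(\ref{flat}) stationary we set
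\begin{equation}\label{Psi}
\Psi_k=U^{(k+1)/2}V^{(2s+1-k)/2}\psi_k
\end{equation}
and rescale the frame,
\begin{equation}\label{frame}
L=Un=\frac{\partial_\tau+\partial_\xi}{\sigma}+X\partial_X+Y\partial_Y,\qquad
\Lb=Vl=\frac{\partial_\tau-\partial_\xi}{\rho}+X\partial_X+Y\partial_Y,\qquad
M=\eta m=\partial_X+i\partial_Y.
\end{equation}
The $\Psi_k$ are periodic in $\xi$. For fermions they may also be antiperiodic, which changes nothing below. Since $LU=-2U$, $\Lb V=-2V$ and $LV=\Lb U=0$, we obtain
\begin{equation}\label{sys}
(L+k+1)\Psi_k-M\Psi_{k+1}=F_k,\qquad
(\Lb+2s-k)\Psi_{k+1}-\bar M\Psi_k=F_k',\qquad
\mathrm{Im}\,\Psi\big|_{Y=0}=0.
\end{equation}
The source $F=(F_k,F'_k)$ vanishes for the fermion. We keep it, and keep $s$ general, for use in Section III.

All fields are taken to be smooth. We write $\|\cdot\|_j$ and $\|\cdot\|_{j,\infty}$ for the sums of the $L^2(d\xi\,dX\,dY)$ norms and of the supremum norms on $\Sigma_\tau$ of all derivatives in $(\tau,\xi,X,Y)$ of order at most $j$. Sobolev's inequality gives $\|\cdot\|_{j,\infty}\le C\|\cdot\|_{j+2}$. Equivalent norms result if we differentiate with $\partial_Y$ and
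\begin{equation}
(Z_1,Z_2,Z_3)=(L,\Lb,\partial_X).
\end{equation}
The fields $Z_a$ are tangent to the surfaces of constant $y$. Constants may always depend on $r_\pm$.

\subsection{Decay of the Fermionic Perturbation}

For each $k$, Eq.~(\ref{sys}) has the form
\begin{equation}\label{pair}
(L+c)P-MQ=I,\qquad(\Lb+c')Q-\bar MP=I',
\end{equation}
with $c,c'\ge1$ and with $P,Q$ real at $Y=0$. Consider the current
\begin{equation}\label{J}
J=|P|^2L+|Q|^2\Lb-2\,\mathrm{Re}(\bar PQ\,M).
\end{equation}
With respect to $d\tau\,d\xi\,dX\,dY$ we have $\mathrm{div}\,L=\mathrm{div}\,\Lb=2$ and $\mathrm{div}\,M=0$. Therefore
\begin{equation}\label{div}
\mathrm{div}\,J+2(c-1)|P|^2+2(c'-1)|Q|^2=2\,\mathrm{Re}(\bar PI+\bar QI').
\end{equation}
The components we need are
\begin{equation}
J^\tau=\frac{|P|^2}{\sigma}+\frac{|Q|^2}{\rho},\qquad
J^X=X(|P|^2+|Q|^2)-2\,\mathrm{Re}(\bar PQ),\qquad
J^Y=Y(|P|^2+|Q|^2)+2\,\mathrm{Im}(\bar PQ).
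\end{equation}
There is no flux through $Y=0$. On the faces $X=\pm2$ and $Y=2$ the outward flux is at least $|P|^2+|Q|^2$. Hence $E=\int_{\Sigma_\tau}J^\tau$ satisfies
\begin{equation}\label{energy}
\frac{dE}{d\tau}+2\sigma\left[\min(c,c')-1\right]E\le C\sqrt E\,\left(\|I\|_0+\|I'\|_0\right).
\end{equation}

This gives no decay when $c$ or $c'$ equals one. To gain damping we differentiate Eq.~(\ref{flat}) along the translations of the Poincar\'e boundary, and define
\begin{equation}\label{Palpha}
\Psi^\alpha_k=U^{(k+1)/2+\alpha_1}V^{(2s+1-k)/2+\alpha_2}\eta^{\alpha_3}\,
\partial_U^{\alpha_1}\partial_V^{\alpha_2}\partial_x^{\alpha_3}\psi_k .
\end{equation}
Because $U\partial_U=-L/2$, $V\partial_V=-\Lb/2$ and $\eta\partial_x=\partial_X$, this equals $(-1/2)^{\alpha_1+\alpha_2}Z^\alpha\Psi_k$ plus $Z$-derivatives of lower order with constant real coefficients. It therefore has the periodicity of $\Psi_k$ and is real at $Y=0$. The translations commute with Eq.~(\ref{flat}), so $(\Psi_k^\alpha,\Psi_{k+1}^\alpha)$ solves Eq.~(\ref{pair}) with
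\begin{equation}\label{cc}
c=k+1+2\alpha_1+\alpha_3,\qquad c'=2s-k+2\alpha_2+\alpha_3.
\end{equation}
Its source is $(-1/2)^{\alpha_1+\alpha_2}Z^\alpha F$ plus $Z$-derivatives of $F$ of lower order. Notice that
\begin{equation}
\min(c,c')-1\ge q(\alpha)\equiv2\min(\alpha_1,\alpha_2)+\alpha_3.
\end{equation}
Now consider a solution on $0\le\tau\le T$. Fix $\nu$ with $0<\nu<2\sigma$ and $\nu\ne\sigma$, and put
\begin{equation}
B_j=\|\Psi\|_j\big|_{\tau=0}+\sup_{0\le\tau\le T}e^{\nu\tau}\|F\|_j .
\end{equation}
Integration of Eq.~(\ref{energy}) gives
\begin{equation}\label{deep}
\|\Psi^\alpha\|_0\le CB_{|\alpha|}e^{-\nu\tau}\qquad\text{whenever }q(\alpha)\ge2.
\end{equation}
Here and below $C$ is independent of $T$.

We next pass to the transverse derivatives $\partial_\perp=(\partial_X,\partial_Y)=\eta(\partial_x,\partial_y)$. Equation (\ref{flat}) implies $(nl-m\bar m)\psi_k=0$, that is,
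\begin{equation}\label{wave}
\partial_y^2\psi_k=(4\partial_U\partial_V-\partial_x^2)\psi_k .
\end{equation}
It also expresses each $\partial_y\psi_k$ through first derivatives in $U,V,x$. In a transverse derivative of order $i$, we remove the factors $\partial_y$ in pairs by Eq.~(\ref{wave}). Each pair is replaced by $\partial_U\partial_V$ or $\partial_x^2$ and so contributes $2$ to $q$. At most one $\partial_y$ remains, and replacing it by $\partial_U$, $\partial_V$ or $\partial_x$ does not lower $q$. Restoring the weights and the source, we find
\begin{equation}
\partial_\perp^i\Psi=\sum_{|\alpha|=i,\ q(\alpha)\ge i-1}C_\alpha\Psi^\alpha+(\text{derivatives of $F$ of order less than $i$}),
\end{equation}
with constant matrices $C_\alpha$. By Eq.~(\ref{deep}), $\|\partial_\perp^i\Psi\|_0\le CB_ie^{-\nu\tau}$ for all $i\ge3$. The same reasoning applies to derivatives of $\Psi$ in $\tau$ and $\xi$, since these commute with Eq.~(\ref{sys}). Sobolev's inequality then yields
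\begin{equation}\label{third}
\|\partial_\perp^3\Psi\|_{j,\infty}\le CB_{j+5}\,e^{-\nu\tau}.
\end{equation}

Finally we descend to lower derivatives by reading Eq.~(\ref{sys}) as a set of transport equations. From $\partial_\perp L=(L+1)\partial_\perp$, and likewise for $\Lb$, we get
\begin{equation}\label{transport}
\begin{split}
(L+k+1+i)\,\partial_\perp^i\Psi_k&=M\partial_\perp^i\Psi_{k+1}+\partial_\perp^iF_k\qquad(k<2s),\\
(\Lb+1+i)\,\partial_\perp^i\Psi_{2s}&=\bar M\partial_\perp^i\Psi_{2s-1}+\partial_\perp^iF'_{2s-1}.
\end{split}
\end{equation}
Followed into the past, the integral curves of $L$ and $\Lb$ contract toward $X=Y=0$, so they stay in $\mathcal D$ until they reach $\Sigma_0$. Along them Eq.~(\ref{transport}) has a damping rate of at least $(i+1)\sigma$ per unit $\tau$. For $i=2$ this exceeds $\nu$, and the right side is bounded by Eq.~(\ref{third}). Thus $\partial_\perp^2\Psi$ decays like $e^{-\nu\tau}$. The same step then works for $i=1$. For $i=0$ it gives the rate $\min(\nu,\sigma)$. Including up to $j$ derivatives in $\tau$ and $\xi$, we conclude that
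\begin{equation}\label{lin}
\|\Psi\|_{j,\infty}\le CB_{j+5}\,e^{-\min(\nu,\sigma)\tau},\qquad
\|\partial_\perp\Psi\|_{j,\infty}\le CB_{j+5}\,e^{-\nu\tau}.
\end{equation}

For the fermion $F=0$, and we may take $\nu>\sigma$. Thus \emph{every smooth massless Dirac field with reflecting boundary condition decays like $e^{-\sigma\tau}$, together with all its derivatives}. The rate is attained by $\Psi_0=e^{-\sigma\tau}f(\tau-\xi)$, $\Psi_1=0$, with $f$ real.

\section{Gravitational Perturbation}

We now turn to Eq.~(\ref{einstein}) itself, without linearizing it. The reflecting boundary condition is that the metric has a smooth conformal extension whose conformal boundary is that of the string.

\subsection{Perturbation Equations}

We use the Fefferman-Graham gauge
\begin{equation}\label{FG}
ds^2=y^{-2}\tilde g,\qquad \tilde g=dy^2+\gamma_{\mu\nu}dx^\mu dx^\nu,\qquad \gamma\big|_{y=0}=-dU\,dV+dx^2,
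\end{equation}
where $x^\mu=(U,V,x)$ and $\gamma$ is smooth up to $y=0$. Near the boundary these coordinates exist and are uniquely determined by their boundary values \cite{FG}. We define $(\tau,\xi,X,Y)$ from them as before. By uniqueness of the gauge, the identification is still $\xi\sim\xi+2\pi$. Part of what we prove is that the coordinates remain regular throughout $\mathcal D$.

Let $e_a$, $a=1,2,3$, be the frame which equals $(-2\partial_U,-2\partial_V,\partial_x)$ at $y=0$ and is parallel along $\partial_y$ for $\tilde g$. Let $\theta^a$ be the dual forms, and let $\omega^a{}_b$ and $K^a=\omega^a{}_y$ be the connection forms of $\tilde g$. All these forms annihilate $\partial_y$. Capital indices run over $a$ and $y$, with $\theta^y=dy$, and indices are moved with $\tilde g$.

For an Einstein metric the Bianchi identity reads $y\tilde\nabla^AC_{ABCD}=C_{yBCD}$, where $C$ is the Weyl tensor of $\tilde g$. In four dimensions $C_{yBCD}$ determines $C$, so $C$ vanishes at $y=0$. The tensor $W=C/y$ is therefore smooth and obeys
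\begin{equation}\label{bianchi}
\tilde\nabla^AW_{ABCD}=0.
\end{equation}
The physical coframe $\theta^A/y$ has the connection forms $\omega^a{}_b$ and $K^a-\theta^a/y$. By Eq.~(\ref{einstein}) its curvature forms are $-y^{-2}\theta^A\wedge\theta^B+yW^{AB}$, where $W^{AB}=\frac12W^{AB}{}_{CD}\theta^C\wedge\theta^D$. Let $D$ and $\mathcal R^{ab}$ be the covariant exterior derivative and the curvature of $\omega^a{}_b$. Cartan's equations become
\begin{gather}
D\theta^a=dy\wedge K^a,\qquad DK^a-y^{-1}dy\wedge K^a=yW^{ay},\label{c1}\\
\mathcal R^{ab}-K^a\wedge K^b+y^{-1}(\theta^a\wedge K^b+K^a\wedge\theta^b)=yW^{ab}.\label{c2}
\end{gather}
Smoothness in the second equation of (\ref{c1}) requires $K^a=yS^a$ with $S^a$ smooth, and that equation then says $DS^a=W^{ay}$. On the flat boundary Eq.~(\ref{c2}) reduces to $\theta^a\wedge S^b+S^a\wedge\theta^b=0$, whose contractions give $S^a=0$. Restricting $DS^a=W^{ay}$ to the boundary, we obtain
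\begin{equation}\label{bc}
W_{aybc}\big|_{y=0}=0.
\end{equation}
Contracting Eqs.~(\ref{c1}) and (\ref{c2}) with $\partial_y$, we also obtain
\begin{equation}\label{ode0}
\partial_y\theta^a=yS^a,\qquad\partial_yS^a=W^a{}_{yyc}\theta^c,\qquad\partial_y\omega^a{}_b=yW^a{}_{byc}\theta^c .
\end{equation}

Take $n=e_1$, $l=e_2$, $m=e_3+i\partial_y$ and introduce the Newman-Penrose components
\begin{equation}
\psi_0=W_{lmlm},\quad\psi_1=W_{lnlm},\quad\psi_2=W_{lm\bar mn},\quad\psi_3=W_{ln\bar mn},\quad\psi_4=W_{n\bar mn\bar m}.
\end{equation}
Their imaginary parts contain exactly one index $y$. By Eq.~(\ref{bc}) they are all real at the boundary, just as for the fermion. We define $\Psi_k$ by Eq.~(\ref{Psi}) with $s=2$. These are the components of $W/\eta$ in the frame $(Un,Vl,\eta m)$, and they are periodic in $\xi$.

The remaining variables are rescaled in the same way. Let $(w_1,w_2,w_3)=(U,V,\eta)$, and let $\zeta^a=(-dU/2U,\,-dV/2V,\,dx/\eta)$ be the forms dual to the fixed fields $Z_a$. With no summation over the labels of $w$, put
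\begin{equation}
\frac{\theta^a}{w_a}=(\delta^a_c+h^a{}_c)\zeta^c,\qquad
\frac{\eta^2S^a}{w_a}=p^a{}_c\zeta^c,\qquad
\frac{w_b}{w_a}\,\omega^a{}_b=\chi^a{}_{bc}\zeta^c .
\end{equation}
The collection $u=(h,p,\chi)$ vanishes for the string, and $h$ measures the perturbation of the metric. Since $\partial_Y=\eta\partial_y$, Eq.~(\ref{ode0}) becomes
\begin{equation}\label{ode}
\partial_Yh=Yp,\qquad\partial_Yp=\mathcal A(\Psi)(1+h),\qquad\partial_Y\chi=Y\mathcal B(\Psi)(1+h),\qquad u\big|_{Y=0}=0,
\end{equation}
where $\mathcal A$ and $\mathcal B$ are real-linear with constant coefficients. The metric on each slice is thus determined by the curvature on the same slice, so errors in the metric cannot accumulate in time.

In Newman-Penrose form, Eq.~(\ref{bianchi}) is Eq.~(\ref{flat}) with $s=2$, supplemented by terms bilinear in $\psi$ and the connection coefficients $\omega^a{}_b(e_c)$, $yS^a(e_c)$ \cite{NP}. The rescaled frame is
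\begin{equation}
w_ae_a=Z_a+H^b{}_aZ_b,\qquad H=(1+h)^{-1}-1,
\end{equation}
and the rescaled connection coefficients are $\chi(1+H)$ and $Yp(1+H)$. All terms in a given equation have the same boost weight and the same dimension, so no explicit power of $U$ or $V$ survives the rescaling. Hence $\Psi$ satisfies Eq.~(\ref{sys}) with $s=2$ and
\begin{equation}\label{F}
\begin{split}
F_k&=-H^b{}_1Z_b\Psi_k+H^b{}_3Z_b\Psi_{k+1}+(G\Psi)_k,\\
F'_k&=-H^b{}_2Z_b\Psi_{k+1}+H^b{}_3Z_b\Psi_k+(G'\Psi)_k .
\end{split}
\end{equation}
The entries of $G$ and $G'$ are constant linear combinations of those of $\chi(1+H)$, $Yp(1+H)$ and $H$. The last of these arise when the frame acts on the weights in Eq.~(\ref{Psi}). We will use only that $H,G,G'$ are smooth functions of $(Y,u)$ which vanish at $u=0$, and that $H$ is real. Equations (\ref{sys}), (\ref{ode}) and (\ref{F}) are exact.

\subsection{Nonlinear Energy Estimate}

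Consider a smooth solution on $0\le\tau\le T$ with $\|\Psi\|_{0,\infty}\le\delta$, where $\delta$ is small and depends only on $r_\pm$. Put $j_*=\lfloor j/2\rfloor+1$. In this subsection $C$ may depend on $j$ and on an upper bound for $\|\Psi\|_{j_*,\infty}$, but not on $T$. In a product of derivatives of total order at most $j+1$, at most one factor has order greater than $j_*$. We estimate the factor of highest order in $L^2$ and the others in the supremum norm.

We begin with the metric. Equation (\ref{ode}) is linear in $u$, has zero initial values, and is integrated over $0\le Y\le2$. We differentiate it in $\tau,\xi,X$ and apply Gronwall's inequality in $Y$, inductively in the number of derivatives. Derivatives in $Y$ are then read off from the equation. This gives
\begin{equation}\label{u}
\|u\|_j\le C\|\Psi\|_j,\qquad\|u\|_{i,\infty}\le C\|\Psi\|_{i,\infty}\quad(i\le j_*).
\end{equation}
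In particular $h$ is small if $\delta$ is small, and $H,G,G'$ obey the same bounds as $u$. From Eq.~(\ref{F}) it follows that
\begin{equation}\label{Fest}
\|F\|_{j-1}\le C\|\Psi\|_{j_*,\infty}\|\Psi\|_j .
\end{equation}

Next we recover the normal derivatives. Every $\Psi_k$ occurs under $M$ or $\bar M$ in Eq.~(\ref{sys}), while $F$ contains only $Z$-derivatives. We can therefore solve for $\partial_Y\Psi$ in the form
\begin{equation}
\partial_Y\Psi=A^a(u)Z_a\Psi+A^0(Y,u)\Psi
\end{equation}
with smooth matrices $A^a,A^0$. Differentiate this $j-1$ times. A derivative of order $j$ containing $i\ge1$ factors $\partial_Y$ is then expressed by derivatives containing $i-1$ such factors. By Eq.~(\ref{u}) the remainder is bounded in $L^2$ by $C\|\Psi\|_{j-1}$. Induction on $j$ and $i$ yields
\begin{equation}\label{normal}
\|\Psi\|_j\le C\sum_{|\alpha|\le j}\|\Psi^\alpha\|_0 .
\end{equation}

It remains to estimate $\Psi^\alpha$ for $|\alpha|\le j$ without losing a derivative. The pair $(\Psi^\alpha_k,\Psi^\alpha_{k+1})$ solves Eq.~(\ref{pair}) with the constants (\ref{cc}). Its source contains derivatives of order $j+1$ only through the terms $HZ\Psi^\alpha$, which we move to the left side. This replaces $L,\Lb,M$ by
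\begin{equation}
\tilde L=L+H^b{}_1Z_b,\qquad\tilde{\Lb}=\Lb+H^b{}_2Z_b,\qquad\tilde M=M+H^b{}_3Z_b .
\end{equation}
What is left of the source is a sum of products of a derivative of $H$, $G$ or $G'$ with a derivative of $\Psi$. Each factor has order at most $j$, and the total order is at most $j+1$. Its $L^2$ norm is therefore at most $C\|\Psi\|_{j_*,\infty}\|\Psi\|_j$.

Now form the current (\ref{J}) with $\tilde L,\tilde{\Lb},\tilde M$. The divergences of these fields differ from $2,2,0$ by $O(\|u\|_{1,\infty})$. The identity (\ref{div}) therefore holds up to an error $O(\|u\|_{1,\infty})(|P|^2+|Q|^2)$. The flux through $Y=0$ still vanishes, because $H=0$ there. For small $\delta$ the flux through the other faces is still outward, and $J^\tau$ is comparable to $|P|^2+|Q|^2$. Let $E_j$ be the sum of the resulting energies over $k=0,\dots,3$ and $|\alpha|\le j$. Using $c,c'\ge1$ and Eq.~(\ref{normal}), we arrive at
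\begin{equation}\label{Ej}
C^{-1}\|\Psi\|_j^2\le E_j\le C\|\Psi\|_j^2,\qquad
\frac{dE_j}{d\tau}\le C\|\Psi\|_{j_*,\infty}E_j .
\end{equation}

\subsection{Global Existence and Decay}

We need Friedrich's local existence theorem (\cite{F95}; see also Theorem 3.1 of \cite{F14}). Take smooth Cauchy data for Eq.~(\ref{einstein}) with a smooth conformal completion to a compact orientable manifold with boundary, on which $W$ is smooth. Prescribe a smooth conformal structure on the timelike boundary, orthogonal to the slice, which satisfies the corner conditions with these data to all orders. Then for a short time there is a solution with a smooth conformal extension which induces the data, and it is unique up to diffeomorphisms.

We use this theorem in the domain of dependence of a slice $\Sigma_\tau$ and the boundary $Y=0$, to which it localizes in the usual way. Friedrich's reduced equations are symmetric hyperbolic, with one free complex function as boundary datum. One extends their initial values smoothly across $X=\pm2$ and $Y=2$, keeping the gauge conditions at $Y=0$. One then extends the boundary datum by Borel's lemma so that the corner conditions hold. The constraints propagate by a hyperbolic system which needs no boundary data, and none of the systems involved has a characteristic speed above that of light. In the domain of dependence the solution therefore satisfies Eq.~(\ref{einstein}) and the boundary condition, and it does not depend on the extensions.

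We call data on $\Sigma_0$ \emph{admissible} if they are induced by a smooth solution of the form (\ref{FG}) on an arbitrarily short interval of $\tau$. By the theorem just quoted, this expresses the constraints and the corner conditions, together with the choice of the initial slice as a level set of $\tau$. Their size is measured by
\begin{equation}
\epsilon=\|\Psi\|_{14}\big|_{\tau=0},
\end{equation}
in which the time derivatives are fixed by the field equations. If $\epsilon=0$, then $u$ and its first derivatives vanish on $\Sigma_0$ and the data are those of the string. We therefore assume that $\epsilon$ is small and positive.

Let $T$ be the supremum of the times up to which a smooth solution of the form (\ref{FG}) exists and satisfies
\begin{equation}\label{boot}
\|\Psi\|_{8,\infty}\le\sqrt\epsilon\,e^{-3\sigma\tau/4}.
\end{equation}
Sobolev's inequality shows that $T>0$. For $j=14$ we have $j_*=8$, and the right side of Eq.~(\ref{boot}) is integrable in $\tau$. Equations (\ref{Ej}) and (\ref{Fest}) therefore give, for $\tau<T$,
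\begin{equation}
\|\Psi\|_{14}\le C\epsilon,\qquad\|F\|_{13}\le C\epsilon^{3/2}e^{-3\sigma\tau/4}.
\end{equation}
We now apply Eq.~(\ref{lin}) with $j=8$ and $\nu=3\sigma/4$. Since $B_{13}\le C\epsilon$, we find
\begin{equation}\label{improved}
\|\Psi\|_{8,\infty}\le C\epsilon\,e^{-3\sigma\tau/4},
\end{equation}
with $C$ depending only on $r_\pm$. For small $\epsilon$ this is at most half of the bound (\ref{boot}).

Higher derivatives need no further smallness. Suppose that, for some $j\ge14$,
\begin{equation}\label{high}
\|\Psi\|_j\le C_j,\qquad\|\Psi\|_{j-6,\infty}\le C_je^{-3\sigma\tau/4},
\end{equation}
where $C_j$ depends on the data but not on $T$. Since $(j+1)_*\le j-6$, Eq.~(\ref{Ej}) bounds $\|\Psi\|_{j+1}$. Equation (\ref{Fest}) then gives $\|F\|_j=O(e^{-3\sigma\tau/4})$, and Eq.~(\ref{lin}) gives the same decay for $\|\Psi\|_{j-5,\infty}$. By induction Eq.~(\ref{high}) holds for every $j\ge14$.

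Assume that $T$ is finite. All derivatives of $\Psi$ and $u$ are bounded and $h$ is small, so the metric extends smoothly to $\Sigma_T$. This slice is spacelike. It is orthogonal to the boundary because it contains the $y$-lines, and its data satisfy the constraints and the corner conditions by continuity. Friedrich's theorem continues the solution beyond $\Sigma_T$, and the continuation joins smoothly because the data determine the Taylor series there.

The gauge continues as well. The $y$-lines are the characteristics of a first-order equation which is regular up to the boundary \cite{FG}, so they depend smoothly on their starting points. As $\Sigma_T$ is compact, they still provide coordinates for $|X|\le2$, $0\le Y\le2$ and $\tau$ slightly larger than $T$. The faces $X=\pm2$ and $Y=2$ remain spacelike, with future directed curves leaving through them. The added slab thus lies in the domain of dependence. By Eq.~(\ref{improved}), the bound (\ref{boot}) persists for a short time. This contradicts the definition of $T$, so $T=\infty$.

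We can now improve the rate. Equations (\ref{Fest}) and (\ref{improved}) give $\|F\|_7\le C\epsilon^2e^{-3\sigma\tau/2}$. Using Eq.~(\ref{lin}) again, with $j=2$ and $\nu=3\sigma/2$, we get $\|\Psi\|_{2,\infty}\le C\epsilon e^{-\sigma\tau}$. By Eq.~(\ref{high}) the same step works at every order. The corresponding bounds for the metric follow from Eqs.~(\ref{ode}) and (\ref{u}). We have proved our main result.

\emph{For every $0\le r_-<r_+$ there are constants $\epsilon_0,C>0$ such that all admissible data with $\epsilon\le\epsilon_0$ have a unique smooth vacuum development of the form (\ref{FG}) on the whole of $\mathcal D$, and}
\begin{equation}\label{main}
\|\Psi\|_{2,\infty}+\|u\|_{2,\infty}\le C\epsilon\,e^{-(r_+-r_-)\tau},\qquad
|h|\le C\epsilon\,Y^3e^{-(r_+-r_-)\tau}.
\end{equation}
\emph{All higher derivatives decay at the same rate. The solution converges to the black string with the original values of $r_\pm$.}

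The region $\mathcal D$ covers the exterior of the perturbed string to the future of $\Sigma_0$. A future directed causal vector has the form $v=a\tilde L+b\tilde{\Lb}+\mathrm{Re}(\bar\kappa\tilde M)$ with $a,b\ge0$ and $|\kappa|\le2\sqrt{ab}\le a+b$. It satisfies
\begin{equation}
v(R)\ge(a+b)(R-1-C\epsilon),\qquad R=\sqrt{X^2+Y^2}.
\end{equation}
No signal from $R>1+C\epsilon$ can therefore reach the exterior infinity $Y=0$, $|X|<1$. From $R<1-C\epsilon$, an inward causal curve with $a=b$ does reach it. The event horizon thus persists and stays within $O(\epsilon)$ of $R=1$.

\subsection{Exact Solutions and Late-Time Behavior}

The rate in Eq.~(\ref{main}) can be tested on Siklos waves \cite{Siklos},
\begin{equation}\label{siklos}
ds^2=y^{-2}\left[-dU\,dV+dx^2+dy^2+\mathcal H(V,x,y)\,dV^2\right],\qquad
\Big(\partial_x^2+\partial_y^2-\frac2y\partial_y\Big)\mathcal H=0,
\end{equation}
which solve Eq.~(\ref{einstein}) exactly. Since $\tau-\xi=-\rho^{-1}\ln V$, we may choose
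\begin{equation}\label{profile}
\mathcal H=y^3\,V^{-5/2+\sigma/(2\rho)}f(\tau-\xi)
\end{equation}
with any smooth real $2\pi$-periodic function $f$. The metric is in the gauge (\ref{FG}). It differs from the string by
\begin{equation}
y^{-2}\mathcal H\,dV^2=\rho^2\,Ye^{-\sigma\tau}f(\tau-\xi)\,(d\tau-d\xi)^2,
\end{equation}
which is periodic in $\xi$ and smooth on $\mathcal D$. The only nonzero curvature component is $\psi_0\propto y^{-1}(\partial_x+i\partial_y)^2\mathcal H$. Hence $\Psi_0$ is a nonzero constant multiple of $e^{-\sigma\tau}f(\tau-\xi)$. Its value at $Y=0$ is a component of the rescaled Weyl tensor in a fixed boundary frame, and cannot be changed by a choice of bulk coordinates. As $f$ may be arbitrarily small, \emph{the rate $r_+-r_-$ is optimal}.

Exchanging $U$ with $V$ and $\sigma$ with $\rho$ gives waves which travel the other way, with $\Psi_4\propto e^{-\rho\tau}f(\tau+\xi)$. Pulses of the two kinds supported on disjoint arcs of the $\xi$ circle can be superposed exactly for a short time, and the profile $y^3$ can be replaced by others such as $xy^3$. This provides explicit admissible data which depend on all the spatial coordinates. The pulses later collide, and Eq.~(\ref{main}) controls the outcome.

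The waves (\ref{profile}) and their mirror images also describe the general solution at late times. By our main result $F=O(e^{-2\sigma\tau})$ with all derivatives. Take $\sigma<\nu<2\sigma$ with $\nu\ne\rho$. Equation (\ref{lin}) gives $\partial_\perp\Psi=O(e^{-\nu\tau})$, so to this accuracy $\Psi$ equals its value at $X=Y=0$. There Eq.~(\ref{sys}) reads
\begin{equation}
\left[\partial_\tau+\partial_\xi+(k+1)\sigma\right]\Psi_k=O(e^{-\nu\tau})\quad(k\le3),\qquad
\left(\partial_\tau-\partial_\xi+\rho\right)\Psi_4=O(e^{-\nu\tau}).
\end{equation}
Integrating along $\tau\mp\xi=\mathrm{const}$, we obtain smooth real periodic functions $f_1,f_2$ such that
\begin{equation}\label{ring}
\Psi_0=e^{-\sigma\tau}f_1(\tau-\xi)+O(e^{-\nu\tau}),\qquad
\Psi_4=e^{-\rho\tau}f_2(\tau+\xi)+O(e^{-\nu\tau}),\qquad
\Psi_{1,2,3}=O(e^{-\nu\tau})
\end{equation}
for every $\nu<2\sigma$. If $\rho\ge2\sigma$, the second wave is absorbed in the error term.

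\subsection{Compactified Extra Dimension}

To compare with the thresholds of \cite{LW}, we finally cut off the $z$ direction by one or two $\mathbb Z_2$-symmetric branes of pure tension. Here we work only to linear order. Writing $X+iY=Re^{i\vartheta}$, a brane lies at constant $\vartheta$, with $\cos\vartheta=\tanh z$. The half plane is replaced by a sector.

The background Weyl tensor vanishes. The linearized $\Psi$ is therefore gauge invariant, is unaffected by the bending of the branes, and obeys the differential equations (\ref{sys}) with $F=0$. The junction condition makes the extrinsic curvature of a brane a constant multiple of its metric. By the Codazzi equation, the Weyl components with exactly one normal index then vanish on the brane. This is Eq.~(\ref{bc}) in the rotated frame $e^{-i\vartheta}m$, so $e^{-i(2-k)\vartheta}\Psi_k$ is real there. The flux of $J$ through the brane is $2\,\mathrm{Im}(e^{i\vartheta}\bar\Psi_k\Psi_{k+1})=0$. For fermions $J$ is the rescaled Dirac current, whose flux vanishes under the bag condition.

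Call a perturbation normalizable if its energy is finite and its flux through $R=R_0$ tends to zero with $R_0$, so that no energy is supplied from $r=\infty$. Integrating Eq.~(\ref{div}) over the part $R\le1$ of the sector gives $dE/d\tau\le0$ for every such perturbation which is regular on the future horizon. \emph{No normalizable mode of the curvature or of the fermion field grows, for any positions of the branes and any $m_{\rm KK}^2$.} The growing modes allowed in \cite{LW} retain the slower of the two fall-offs at $r=\infty$. Our identity shows that they must either be non-normalizable or carry no curvature, in agreement with \cite{Kang,MM}.

\section{Conclusions and Discussions}

We have shown that every non-extremal BTZ black string is nonlinearly asymptotically stable under reflecting boundary conditions. The perturbation needs no symmetry, it decays at the optimal rate $r_+-r_-$, and its leading behavior is given by Eq.~(\ref{ring}). The rates $r_+\mp r_-$ of the two waves are $2\pi$ times the left and right temperatures of the BTZ black hole. For $r_+=1$, $r_-=0$ they agree with the fundamental tensor frequency $\omega=-i(\sqrt{1+m_{\rm KK}^2}-1)$ observed numerically in \cite{LW}, evaluated at $m_{\rm KK}^2=3$.

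The contrast with $AdS$ and Schwarzschild-$AdS$ has a geometrical explanation. The horizon of the string reaches conformal infinity, so a reflecting boundary cannot confine radiation away from it. The parameters $r_\pm$ enter the conformal structure of the boundary, which acts as a heat bath and fixes the final state. Our result concerns small perturbations, and does not conflict with the entropy comparison of \cite{EHM}, which involves a different solution in the presence of branes.

Some questions remain open. With branes of nonzero tension our argument is only linear, and a nonlinear treatment would have to control the edge where a brane meets infinity. In the extremal limit the decay rate vanishes and our estimates degenerate. The black holes localized on a brane have a nonzero Weyl tensor, which couples the metric to the curvature perturbation already at linear order, so their stability requires further ideas.

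\end{document}
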